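\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ebr}{\mathrm E^{\mathrm{br}}}
\newcommand{\Var}{\mathbb V\mathrm{ar}}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}

\title[The 2d KPZ equation in the supercritical regime]{Loss of coherence for the two-dimensional KPZ equation in the entire supercritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $h$ solve the KPZ equation in the plane, with noise mollified on scale $\eps$ and of strength $\hat\beta\sqrt{2\pi/\log\eps^{-1}}$. For $\hat\beta<1$, Caravenna, Sun and Zygouras proved that its fluctuations are of Edwards--Wilkinson type. We treat every $\hat\beta>1$, as well as every fixed noise strength. We show that, up to a stretched exponentially small error, the height at a point contains a Gaussian summand of polynomially large variance which is independent of the heights at distant points. In particular the fluctuations diverge at least like a power of $1/\eps$, and the correlations of the phase $e^{ih}$ decay at least like a stretched exponential, in space and in time. At fixed noise strength, this proves the absence of quasi-long-range order that was predicted for the isotropic KPZ equation in the theory of driven-dissipative condensates.
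\end{abstract}

\maketitle

\section{Introduction and main results}

We state one result for logarithmically small noise and one for noise of fixed strength. Both come from a structure theorem which is uniform in the noise strength.

\subsection{KPZ above the critical point}
Let $\xi$ be a space-time white noise on $[0,\infty)\times\R^2$. Fix a smooth, even probability density $j$ supported in the unit ball, and put $j_\eps=\eps^{-2}j(\cdot/\eps)$. The mollified Kardar--Parisi--Zhang equation \cite{KPZ} with flat initial condition is
\begin{equation}\label{eq:KPZ}
\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\,(j_\eps*\xi)-\tfrac12\beta^2\|j_\eps\|_2^2,\qquad h(0,\cdot)=0 .
\end{equation}
Its solution is $h=\log u$, where $\partial_tu=\frac12\Delta u+\beta u\,(j_\eps*\xi)$ in the It\^o sense. As $\eps\downarrow0$, the equation has a transition on the scale
\begin{equation}\label{eq:beta}
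\beta=\hat\beta\,\sqrt{2\pi/\log\eps^{-1}},
\end{equation}
at $\hat\beta=1$ \cite{CSZ17}. For $\hat\beta<1$, the heights at distinct points converge to independent Gaussians of variance $\log\frac1{1-\hat\beta^2}$, so that
\begin{equation}\label{eq:sub}
\E\big[e^{iq(h(t,x)-h(t,y))}\big]\ \longrightarrow\ (1-\hat\beta^2)^{q^2}\qquad(x\ne y).
\end{equation}
After work of Chatterjee and Dunlap \cite{CD}, Caravenna, Sun and Zygouras \cite{CSZ20} proved that $(h-\E h)/\beta$ has an Edwards--Wilkinson limit for all $\hat\beta<1$; see also \cite{Gu}. They asked what happens at and above the critical point.

The critical point is by now well understood. There $u$ converges to the Stochastic Heat Flow \cite{CSZ23,Tsai}, local averages of this flow have logarithms of doubly logarithmic variance \cite{GT}, and a Critical 2D KPZ Process has been constructed \cite{crit}. Above the critical point, there are sharp results on the extinction of $u$ and on the mean of $h$, mostly for the lattice polymer \cite{Lac,BL,BCT,BN}. We are not aware of a published power-law lower bound on the fluctuations of $h$, nor of a counterpart of \eqref{eq:sub}. Our first result provides both.

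\begin{theorem}[Supercritical regime]\label{th:super}
Let $\beta$ be as in \eqref{eq:beta} with $\hat\beta>1$. There is $c>0$ such that, for all $q\ne0$, all distinct $(t,x),(s,y)\in(0,\infty)\times\R^2$ and all sufficiently small $\eps$,
\[
\big|\E\big[e^{iqh(t,x)}\big]\big|+\big|\E\big[e^{iq(h(t,x)-h(s,y))}\big]\big|\le\exp(-\eps^{-c}),
\qquad \Var[h(t,x)]\ge\eps^{-c}.
\]
\end{theorem}

\subsection{Fixed noise strength}
The characteristic function of a height increment is a physical observable. The phase of a driven-dissipative condensate is modelled by the KPZ equation, and $\E[e^{iq(h(t,x)-h(s,y))}]$ is its first-order coherence. Without the nonlinearity, the stationary coherence decays like $|x-y|^{-q^2\beta^2/2\pi}$, which is called quasi-long-range order. Altman, Sieberer, Chen, Diehl and Toner \cite{Alt} predicted that an isotropic nonlinearity, however weak, destroys this order and produces stretched exponential decay. See \cite{Fon} for recent experiments.

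\begin{theorem}[No quasi-long-range order]\label{th:fixed}
Let $\eps=1$ and $\beta>0$. There is $c>0$, and for each $q\neq0$ there is $C<\infty$, such that for all $t\ge s\ge0$ and $x,y\in\R^2$,
\[
\big|\E\big[e^{iq(h(t,x)-h(s,y))}\big]\big|\le C\exp(-r^c),\qquad r:=\min\{t,\ t-s+|x-y|^2\}.
\]
\end{theorem}

The bound is uniform in time, so it passes to every long-time limit of the increments.

\begin{remark}
The physical argument replaces the coherence by $\exp(-\frac12q^2\Var[h(t,x)-h(s,y)])$. For a non-Gaussian field this has no justification: a variable with values in $2\pi\mathbb Z/q$ can have any variance. One must show that the law of an increment is extremely smooth on scales far below its standard deviation.
\end{remark}

This smoothness is the content of our main result. Define the intrinsic time scale
\[
t_*:=\eps^2e^{4\pi/\beta^2}.
\]
Under \eqref{eq:beta} it equals $\eps^{2-2/\hat\beta^2}$, which tends to zero exactly when $\hat\beta>1$.

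\begin{theorem}[Independent Gaussian summand]\label{th:main}
For all $\beta_0,\eta>0$ there are $c>0$ and $R_0<\infty$ with the following property. Let $\eps>0$, $\beta\in(0,\beta_0]$ and $R\ge R_0$ satisfy $\beta^2\log R\ge\eta$. Let $(t_i,x_i)_{0\le i\le n}$, with $n\le R$, be points such that
\[
t_0\ge Rt_*,\qquad 0\le t_i\le t_0,\qquad t_0-t_i+|x_0-x_i|^2\ge Rt_*\qquad(1\le i\le n).
\]
Then, on an extension of the probability space, there are a random vector $(\tilde h_0,\dots,\tilde h_n)$ and a standard Gaussian $\cN$ independent of it such that, with probability at least $1-e^{-R^c}$,
\[
|h(t_0,x_0)-\tilde h_0-R^c\,\cN|+\sum_{i=1}^n|h(t_i,x_i)-\tilde h_i|\le e^{-R^c}.
\]
\end{theorem}

Both characteristic functions above are then at most $e^{-q^2R^{2c}/2}+(2+|q|)e^{-R^c}$ in modulus, and $\Var[h(t_0,x_0)]$ is at least a constant times $R^{2c}$. Theorem~\ref{th:super} follows by taking for $R$ a small constant times $1/t_*$, since then $\beta^2\log R\to4\pi(\hat\beta^2-1)$. Theorem~\ref{th:fixed} follows by taking $R=r/t_*$.

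\begin{remark}
The exponent $c$ is not explicit and certainly not optimal. We do not prove a lower bound on the coherence, and we do not identify a scaling limit for $\hat\beta>1$. The summand $R^c\cN$ should be much smaller than the full fluctuation of $h$, which is expected to be non-Gaussian. Our height is real-valued, so the vortices of a condensate are not part of the model.
\end{remark}

The proof borrows several ideas. Bounding a variance from below by the concentration of the optimal path goes back to \cite{WA,NP}. The waiting argument of Lemma~\ref{lem:wait} is in the spirit of the work of Junk and Lacoin in higher dimensions \cite{JL}. We use Ehrhard's inequality as in \cite{PV}; Gaussian convexity was brought to the critical two-dimensional problem in \cite{LX}. Shear invariance is a classical tool for polymers, see e.g.\ \cite{FH}.

\subsection{Outline}
Section~\ref{sec:steps} reduces Theorem~\ref{th:main} to two propositions on directed polymers. Section~\ref{sec:mom} contains moment bounds. The two propositions are proved in Sections~\ref{sec:power} and~\ref{sec:few}. Appendix~\ref{sec:free} derives a bound on the free energy from known results on the Stochastic Heat Flow.

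\section{Proof steps and main ideas}\label{sec:steps}

\subsection{Rescaling and the directed polymer}
In dimension two, diffusive rescaling changes $\eps$ and preserves $\beta$. We choose units in which $t_*=1$, so that the mollification scale becomes $\delta=e^{-2\pi/\beta^2}$. From now on $T$ is a large parameter and
\begin{equation}\label{eq:standing}
\beta\le\beta_0,\qquad\beta^2\log T\ge\eta,\qquad \Lambda:=\log\log T .
\end{equation}
Constants $c,C$ depend only on $j,\beta_0,\eta$, and all statements are for $T$ large in terms of these. Thus $T^{-C}\le\delta<1$ and $\beta^{-2}\le C\log T$. Replacing $T$ by a fixed power of $T$ only changes $\eta$.

Let $g_t$ be the heat kernel. For a path $X$, put
\[
H_{s,t}(X):=\beta\int_s^t\!\!\int j_\delta(X_r-y)\,\xi(\dd r,\dd y)-\tfrac12\beta^2\|j_\delta\|_2^2(t-s),\qquad
a_{s,t}(x,y):=\log\Ebr\big[e^{H_{s,t}}\big],
\]
where $\Ebr$ averages over a Brownian bridge from $(s,x)$ to $(t,y)$. Let $Z_t:=\int g_t(y)e^{a_{0,t}(0,y)}\dd y$. By Jensen's inequality $\E\log Z_t$ is superadditive, so that
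\[
f:=\lim_{t\to\infty}t^{-1}\E\log Z_t=\sup_{t>0}t^{-1}\E\log Z_t\le0 .
\]
We subtract this linear growth:
\[
A_{s,t}(x,y):=a_{s,t}(x,y)-f(t-s),\qquad U_{s,t}(x):=\log\int g_{t-s}(y-x)\,e^{A_{s,t}(x,y)}\dd y .
\]
We write $a_t,A_t,U_t$ when $s=0$, and omit spatial arguments equal to $0$. Then $\E A_t\le\E U_t\le0$.

The \emph{polymer measure} $\mu$ of length $t$ has density proportional to $e^{H_{0,t}}$ with respect to Brownian motion from the origin. The \emph{weight} of a set $E$ of paths is $e^{U_t}\mu(E)$. By the Feynman--Kac formula, after reversing time at $t_0$ and translating by $x_0$, we have jointly in $i$
\begin{equation}\label{eq:FK}
h(t_i,x_i)=ft_i+U_{t_0-t_i,\,t_0}(x_i-x_0).
\end{equation}

\subsection{Two propositions}
The first step is a power-law bound. Let $x^-=\max(-x,0)$ and
\[
\gamma(t):=\sup_{s\le t}\E[U_s^-],\qquad \Gamma(t):=\Lambda+\sup_{s\le t}\E[A_s^-].
\]

\begin{proposition}[Power-law growth]\label{prop:power}
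We have $\Gamma(T)\ge T^c$.
\end{proposition}

The variance of $U_t$ is large when the position $X_s$ of the polymer can be guessed from the noise after time $s$. In dimension two, a blind guess falls just short of giving a power law. We show that if $\Gamma$ grew slowly, the noise would reveal a number of bits of $X_s$ proportional to $\log T$. This is enough.

The second step says that the near-optimal paths occupy few places, with overwhelming probability. Given $\tau$ and $\rho$, tile the plane by squares $Q$ of side $\rho$, and call $[k\tau,(k+1)\tau]$ the $k$-th \emph{slab}. Let $E_{k,Q}$ be the set of paths that come within distance $1$ of $Q$ during the $k$-th slab. A \emph{dyadic} number is one of $1,2,4,\dots$

\begin{proposition}[Few valleys]\label{prop:few}
There are $c_1\in(0,\frac1{10}]$ and $c>0$ such that the following holds for dyadic $T$, with $K:=T^{c_1/2}$. There are deterministic $\tau,\rho$, with $1\le\tau\le\rho^2$ and $\rho\le T^{1/10}$, such that for each $t\ge T$, with probability at least $1-e^{-T^c}$, the polymer of length $t$ satisfies:
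\begin{enumerate}
\item[(i)] $\mu(\sup_{s\le T}|X_s|>T^2)\le e^{-K}$;
\item[(ii)] for every $k<T/\tau$, at most $\sqrt K$ squares $Q$ have $\mu(E_{k,Q})\ge e^{-K}$.
\end{enumerate}
\end{proposition}

What matters is that the number of squares is much smaller than the tolerance $K$.

\subsection{Extracting a Gaussian variable}
Raising the noise by a constant on all the squares in (ii) adds the same amount to the energy of every relevant path. This would give a Gaussian summand if the squares did not depend on the noise. We therefore first hide the averages of the noise over all squares. This changes polymer probabilities by less than the tolerance, so the squares can be selected from the remaining noise.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $T$ be the largest dyadic number below $R^{1/5}$, and let $t=t_0$. Choose a multiple $T_0$ of $\tau$ such that
\[
v:=\beta^2T_0/\rho^2\in[K/20,K/10].
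\]
Then $T_0\le T$. For the squares $Q$ meeting the ball $B(0,2T^2)$, the processes $B_Q(s):=\rho^{-1}\xi([0,s]\times Q)$, $s\le T_0$, are independent Brownian motions. Let $\xi^\perp$ be the part of the noise orthogonal to them. Then $H_{0,t}=H^\perp+V$, where $H^\perp$ depends only on $\xi^\perp$ and
\[
V(X)=\frac\beta\rho\sum_Q\int_0^{T_0}(j_\delta*\mathbf 1_Q)(X_s)\,\dd B_Q(s)
\]
has variance at most $v$ for every path. Let $\mu^\perp$ be the polymer measure built from $H^\perp$.

Condition on $\xi^\perp$ and fix a set $E$ of paths with $\mu^\perp(E)>0$. The variable $\mu^\perp[e^V\,|\,E]$ has mean at most $e^{v/2}$. Its logarithm is at least $\mu^\perp[V\,|\,E]$, a centred Gaussian of variance at most $v$. Hence it lies in $[e^{-v},e^v]$ with probability at least $1-2e^{-v/2}$. Using this also for the set of all paths, we get
\begin{equation}\label{eq:compare}
e^{-K/5}\mu^\perp(E)\le\mu(E)\le e^{K/5}\mu^\perp(E)\qquad\text{with probability at least }1-4e^{-v/2}.
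\end{equation}

For $k<T_0/\tau$, let $\mathcal S_k$ consist of the squares meeting $B(0,2T^2)$ with $\mu^\perp(E_{k,Q})\ge e^{-K/2}$. Let $\mathcal R$ be the set of paths which stay in $B(0,T^2)$ up to time $T$ and belong to no $E_{k,Q}$ with $k<T_0/\tau$ and $Q\notin\mathcal S_k$. These objects are $\xi^\perp$-measurable. By Proposition~\ref{prop:few} and \eqref{eq:compare}, with probability at least $1-e^{-T^c}$,
\begin{equation}\label{eq:goodR}
\max_k|\mathcal S_k|\le\sqrt K,\qquad\mu(\mathcal R^c)\le e^{-K/4}.
\end{equation}

Work on the $\xi^\perp$-measurable event $\Omega_0:=\{\max_k|\mathcal S_k|\le\sqrt K,\ \mu^\perp(\mathcal R)>0\}$. Let $e$ be the indicator of the union of the boxes $[k\tau,(k+1)\tau]\times Q$ with $Q\in\mathcal S_k$. Given $\xi^\perp$, the variable $\zeta:=\langle\xi,e\rangle/\|e\|_2$ is standard Gaussian and independent of $\xi':=\xi-\zeta e/\|e\|_2$. For every path in $\mathcal R$, the coefficient of $\zeta$ in $H_{0,t}$ is the same number
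\[
\alpha=\beta T_0/\|e\|_2,\qquad\text{and}\qquad\alpha^2\ge v/\sqrt K\ge\sqrt K/20 .
\]
So the log-weight of $\mathcal R$ equals $\alpha\zeta$ plus a function of $(\xi^\perp,\xi')$. On the event \eqref{eq:goodR}, it differs from $U_t$ by at most $2e^{-K/4}$.

Now let $i\ge1$. If $t_0-t_i\ge T$, then \eqref{eq:FK} is $\xi^\perp$-measurable. Otherwise $t_i\ge T$ and $|x_i-x_0|\ge10T^2$. In that case we keep only the paths that stay within $T^2$ of their starting point for a time $T$. The result is $\xi^\perp$-measurable, and by Proposition~\ref{prop:few}(i) the error is at most $2e^{-K}$ with probability at least $1-e^{-T^c}$.

Finally take $c$ so small that $R^c\le\alpha$. Rotating the pair formed by $\zeta$ and an auxiliary standard Gaussian $\zeta'$, write $\alpha\zeta=R^c\cN+(\alpha^2-R^{2c})^{1/2}\cN'$, where $\cN,\cN'$ are independent standard Gaussians given $(\xi^\perp,\xi')$. We absorb the second term in $\tilde h_0$. Off $\Omega_0$ we put $\tilde h_i=0$ and $\cN=\zeta'$. The theorem follows, after decreasing $c$.
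\end{proof}

\section{Moment bounds}\label{sec:mom}

We write $\|\cdot\|_p$ for the norm of $L^p(\P)$, and $\bar\Phi(x)=\P(\cN>x)$. Three facts are used throughout.

\emph{Shear invariance.} For a deterministic continuous path $\varphi$, the field $\xi(r,\cdot+\varphi(r))$ is again a white noise. In particular $w=(x,y)\mapsto A_{s,t}(w)$ is stationary under all translations of $\R^4$.

\emph{Jensen's inequality.} If $m$ is a random probability measure on $\R^4$, independent of the noise in $[s,t]$, then
\begin{equation}\label{eq:jensen}
\log\int e^{A_{s,t}}\dd m\ge\bar A:=\int A_{s,t}\,\dd m,\qquad \E[\bar A^-\,|\,m]\le\E[A_{t-s}^-],\qquad\E|\bar A|\le2\,\E[A^-_{t-s}].
\end{equation}
The same holds for $U$. It follows that $\gamma\le\Gamma-\Lambda$, and that $\Gamma-\Lambda$ is subadditive and continuous.

\emph{Gaussian quantiles.} Let $Y$ be the logarithm of a partition function, with any deterministic weights or restrictions on the paths. Then $Y$ is a limit of convex functions of finitely many Gaussian variables. By Ehrhard's inequality \cite{Ehr} (see \cite{PV}),
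\begin{equation}\label{eq:ehr}
Y\overset{d}{=}\psi(\cN)\quad\text{for a convex nondecreasing function }\psi .
\end{equation}
We call $\psi$ the \emph{profile} of $Y$. The median $\psi(0)$ is at most $\E Y$.

\subsection{Second moment and free energy}

\begin{lemma}\label{lem:second}
We have $\E[Z_t^2]\le C\beta^{-2}e^{Ct}$ for all $t$, and $\E[e^{2a_s}]\le C\beta^{-6}$ for $s\le1$.
\end{lemma}

\begin{proof}
Let $J=j_\delta*j_\delta$ and $r(s):=\|g_{2s}*J\|_\infty\le\min\{(4\pi s)^{-1},C\delta^{-2}\}$. For $\lambda\delta^2\le1$, the identity $\beta^2\log\delta^{-1}=2\pi$ gives
\[
\varrho:=\beta^2\int_0^\infty e^{-\lambda s}r(s)\,\dd s\le1-\beta^2\Big(\frac{\log\lambda}{4\pi}-C\Big).
\]
Also $\varrho\le C\delta^{-2}/\lambda$, and $\varrho$ decreases in $\lambda$. So a large constant $\lambda$ gives $\varrho\le1-c\beta^2$ for all $\beta\le\beta_0$.

Now $\E[Z_t^2]$ is the mean of $\exp(\beta^2\int_0^tJ(\sqrt2B_s)\dd s)$ over a Brownian motion $B$. The $k$-th term of its expansion is at most $e^{\lambda t}\varrho^k$. For $\E[e^{2a_s}]$, $B$ is a bridge from $0$ to $0$. One of the $k+1$ time gaps in the $k$-th term is at least $s/(k+1)$, and its heat kernel is at most $(k+1)g_{2s}(0)$. Removing this kernel and integrating the others bounds the term by $(k+1)^2e^\lambda\varrho^k$. It remains to sum over $k$.
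\end{proof}

The next lemma is proved in Appendix~\ref{sec:free}.

\begin{lemma}\label{lem:free}
We have $f\le-c$.
\end{lemma}

\subsection{Concentration}

\begin{lemma}\label{lem:conc}
Let $p\ge2$. Then $\|a_s\|_p\le C(p+\Lambda)$ for $s\le1$. For every finite nonzero measure $m$ on $\R^4$, the variable $F=\log\int e^{a_t}\dd m$ satisfies
\begin{equation}\label{eq:conc}
\|F-\E F\|_p\le C\sqrt{p(t+1)}\,(p+\Lambda).
\end{equation}
Moreover $|\E a_t|\le C(t+1)\Lambda$, $|f|\le C\Lambda$ and $\Gamma(1)\le C\Lambda$.
\end{lemma}

\begin{proof}
Let $\psi$ be the profile of $a_s$. Since $\E e^{a_s}=1$, we have $\psi(x)\le C(1+x^2)$. By Lemma~\ref{lem:second} and the Paley--Zygmund inequality, $\psi(x_0)\ge-1$ for $x_0=C\sqrt\Lambda$. Comparing $\psi(x_0)$ and $\psi(2x_0)$ shows that the slope of $\psi$ on $(-\infty,x_0]$ is at most $Cx_0$. This proves the first bound. The last three follow from it by superadditivity.

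Cut $[0,t]$ into $\lceil t\rceil$ intervals of length at most $1$. Let $F_k$ be defined like $F$, with the noise switched off in the $k$-th interval. Given the noise elsewhere, $e^{F-F_k}$ has mean one, and $F-F_k$ is at least an average of values of $a$ on that interval. So $\|F-F_k\|_p\le C(p+\Lambda)$. The $k$-th martingale increment of $F$ obeys twice this bound, and the Burkholder--Rio inequality $\|\sum D_k\|_p^2\le(p-1)\sum\|D_k\|_p^2$ \cite{Rio} gives \eqref{eq:conc}.
\end{proof}

\subsection{Uniformity in the endpoints}
Define
\[
M_p(t):=1+\|A_t-\E A_t\|_p,\qquad A_t^*:=\sup_{w\in\R^4}\big(|A_t(w)-\E A_t|-T^{-5}|w|\big)^+ .
\]

\begin{lemma}\label{lem:sup}
For $1\le t\le T$ and $\log T\le p\le T$, we have $\|A_t^*\|_p\le CM_p(t)$.
\end{lemma}

\begin{proof}
Write a bridge with endpoints $w$ as a standard bridge plus an affine function. For a fixed standard bridge, $\nabla_wH_{0,t}$ is a centred Gaussian vector of variance at most $\sigma^2=Ct\delta^{-4}$. It is independent of $H_{0,t}$, because $\nabla J(0)=0$. By Jensen's inequality,
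\[
|\nabla A_t(w)|/\sigma\le\log\Ebr\big[e^{H_{0,t}+|\nabla_wH_{0,t}|/\sigma}\big]-a_t(w),
\]
and the argument of the logarithm has mean at most $C$. With Lemma~\ref{lem:conc}, this gives $\|\nabla A_t(w)\|_{2p}\le T^C$.

Let $Y$ be the supremum of $|A_t-\E A_t|$ on a unit cube. By Morrey's inequality, $Y$ exceeds the maximum over a net of $T^C$ points by a variable of $L^{2p}$ norm at most $1$. A maximum of $T^C$ variables costs a factor $T^{C/p}\le e^C$ in $L^p$. Hence $\|Y\|_p\le CM_p(t)$, and the same bound holds for the supremum on any ball of radius $T^{C'}$. Also $\|Y\|_{2p}\le T^C$, so a cube at distance $r$ contributes at most $\E[Y^{2p}](T^5/r)^p\le(T^C/r)^p$ to $\E[(A_t^*)^p]$. For large $C'$, the cubes with $r\ge T^{C'}$ contribute at most $1$ in total.
\end{proof}

\section{Power-law growth}\label{sec:power}

This section proves Proposition~\ref{prop:power}. We may assume that $\Gamma(T)\le T^{1/20}$.

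\subsection{Waiting for a good stretch of noise}
A large value of $U_s$ cannot be likely, since a long polymer could wait for it.

\begin{lemma}\label{lem:wait}
If $\P(U_s\ge w)\ge q>0$, then $w\le\log(2/q)+10\,\gamma(9s/q)$.
\end{lemma}

\begin{proof}
Let $n=\lceil8/q\rceil$, $\gamma=\gamma(ns)$ and $w'=w-\log(2/q)$. We have
\[
U_{(k+1)s}-U_{ks}=\log\int e^{U_{ks,(k+1)s}(x)}\nu_k(\dd x),
\]
where $\nu_k$ is the endpoint law of the polymer of length $ks$. Given the past, the set $\{U_{ks,(k+1)s}\ge w\}$ has $\nu_k$-mass at least $q/2$ with probability at least $q/2$, and then this increment is at least $w'$.

Let $\varkappa$ be the first $k\ge1$ with $U_{ks}\ge w'-4\gamma$. As $\P(U_{ks}\ge-4\gamma)\ge\frac34$, we get $\P(\varkappa=k+1)\ge\frac q2(\frac34-\P(\varkappa\le n))$ for $k<n$. Summing over $k$ gives $\P(\varkappa\le n)\ge\frac12$. Applying \eqref{eq:jensen} after time $\varkappa s$ yields $\P(U_{ns}\ge w'-6\gamma)\ge\frac14$. But $\E[U_{ns}^+]\le\E[U_{ns}^-]\le\gamma$, so $w'\le10\gamma$.
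\end{proof}

\begin{lemma}\label{lem:log}
For all $t\ge1$, we have $\log t\le C(\gamma(t)+\Lambda)\le C\,\Gamma(t)$.
\end{lemma}

\begin{proof}
For $s\ge\Lambda$, we have $\E Z_s=1$ and $\E[Z_s^2]\le e^{C_1s}$. Therefore
\[
\int_{-\log4}^{C_1s+\log4}e^w\,\P(\log Z_s\ge w)\,\dd w\ge\tfrac14 .
\]
So some $w\le C_1s+\log4$ has $q:=\P(\log Z_s\ge w)\ge e^{-w}/(Cs)$. Apply Lemma~\ref{lem:wait} at level $w-fs$. By Lemma~\ref{lem:free}, we obtain $10\gamma(e^{C_2s})\ge cs-\log(Cs)$ for all $s\ge\Lambda$, which proves the claim.
\end{proof}

The next lemma bounds the cost of fixing the second endpoint.

\begin{lemma}\label{lem:pp}
There is $C_0$ such that, for $s\ge1$ and $t\ge4s$,
\[
\Gamma(t)\le3\Gamma(s)+C\big(\gamma(t(t/s)^{C_0})+\Lambda\big).
\]
\end{lemma}

\begin{proof}
Times up to $3s$ are covered by subadditivity, so it suffices to bound $\E[A_{t+s}^-]$ for $t\ge2s$. Put $\bar\gamma=\gamma(t)+\Lambda$. By Girsanov's theorem and shear invariance, the polymer of length $t$ satisfies, for $r\le t$,
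\begin{equation}\label{eq:shear}
\log\mu[e^{\theta\cdot X_r}]=\tfrac12r|\theta|^2+U_t^\theta-U_t,\qquad U_t^\theta\overset d=U_t .
\end{equation}
Taking $|\theta|=\sqrt{\bar\gamma/t}$ in the four axis directions gives
\begin{equation}\label{eq:spread}
\E\,\mu[|X_r|]\le C\sqrt{t\bar\gamma}.
\end{equation}
So, with probability at least $\frac12$, we have $U_t\ge-4\bar\gamma$ and $\mu(|X_t|\le C\sqrt{t\bar\gamma})\ge\frac12$. Cover this ball by $m$ squares $Q$ of side $\sqrt{s\bar\gamma}$, with $10\le m\le Ct/s$. Let
\[
V_Q:=\log\Big(\frac1{|Q|}\int_Qe^{A_t(0,y)}\dd y\Big).
\]
These variables have a common profile $\psi$. Since $g_t\le1/t$, the event above implies $\max_QV_Q\ge-C\bar\gamma$. Thus $\psi(x_1)\ge-C\bar\gamma$, where $x_1\ge1$ is defined by $\bar\Phi(x_1)=1/(2m)$.

Now let $Q$ be centred at the origin. By Lemma~\ref{lem:log}, $U_t\ge V_Q-C\bar\gamma$. We have $\bar\Phi(2x_1)\ge(t/s)^{-C}$, so Lemma~\ref{lem:wait} gives $\psi(2x_1)\le C\gamma'$, with $\gamma':=\gamma(t(t/s)^{C_0})+\Lambda$. By convexity, the slope of $\psi$ on $(-\infty,x_1]$ is at most $C\gamma'/x_1$. Hence $\E[V_Q^-]\le C\gamma'$. Restricting to paths with $X_t\in Q$ and applying \eqref{eq:jensen} on $[t,t+s]$, we get $A_{t+s}\ge V_Q+\bar A-C\bar\gamma$. So $\E[A^-_{t+s}]\le\Gamma(s)+C\gamma'$.
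\end{proof}

\subsection{Increments of the polymer}
Let $T_1=T^{1/5}$. Under $\mathbf P$, we choose $t$ uniformly in $[T_1,2T_1]$, then the noise, then a path $X$ from the polymer of length $t$.

\begin{lemma}\label{lem:kin}
For $1\le b\le T^{1/10}$ and $s+b\le T_1$, we have $\mathbf E|X_{s+b}-X_s|\le C\sqrt{b\,\Gamma(b)}$.
\end{lemma}

\begin{proof}
Fix $t$, and let $u(\dd x)=g_s(x)e^{A_s(0,x)}\dd x$ and $v(y)=e^{U_{s+b,t}(y)}$. Define
\begin{align*}
F^\theta&:=\log\iint u(\dd x)\,g_b(y-x-b\theta)\,e^{A_{s,s+b}(x,y)}v(y)\,\dd y,\\
F^-&:=\log\iint u(\dd x)\,g_{b/2}(y-x)\,v(y)\,\dd y .
\end{align*}
Then $\log\mu[e^{\theta\cdot(X_{s+b}-X_s)}]=\frac12b|\theta|^2+F^\theta-F^0$, and $F^\theta\overset d=U_t$ by shear invariance. Jensen's inequality in the variable $y-x$ gives $\E F^-\ge\E U_{t-b}$. Since $g_b(z-b\theta)\ge\frac12e^{-b|\theta|^2}g_{b/2}(z)$, \eqref{eq:jensen} gives
\[
F^\theta-F^-\ge\bar A-b|\theta|^2-\log2 .
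\]
The left side has mean at most $d_t:=\E U_t-\E U_{t-b}$. Hence $\E|F^\theta-F^-|\le d_t^++C(\Gamma(b)+b|\theta|^2)$ for all $\theta$, including $\theta=0$.

By superadditivity, $d_t^+\le d_t+\gamma(b)$. The average of $d_t$ over $t$ telescopes and is at most $b\gamma(2T_1)/T_1\le1$. We conclude by taking $|\theta|=\sqrt{\Gamma(b)/b}$ in the four axis directions.
\end{proof}

\subsection{Information carried by a range of scales}
In the rest of this section, let $t_i$ be the first time $t\ge1$ with $\Gamma(t)=4^i\Gamma(1)$, or $T^{1/10}$ if that is smaller. Let $m$ be the first index with $t_m=T^{1/10}$, so that $m\le1+\log\Gamma(T)$. By subadditivity, $t_i\ge4t_{i-1}$ for $1\le i<m$. Fix an integer $k\ge C_0+1$ and put
\[
\ell_i:=\log(t_{i+1}/t_i),\qquad\lambda_i:=\ell_i+\dots+\ell_{i+k-1}-C_0\,\ell_{i-1}.
\]
Let $Y_s$ be $X_s$ plus an independent variable with density $j_\delta$. For fixed $s$ and $t$, let $I_{s,t}[b,a]$ be the mutual information between $Y_s$ and the noise in the time interval $[s+b,s+a]$. Let $\bar I[b,a]$ be its average over $t\in[T_1,2T_1]$ and $s\in[0,T_1/2]$.

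\begin{lemma}\label{lem:info}
There are constants $k'<i_0$ such that $\bar I[t_{i-k'},t_{i+k}]\ge c\lambda_i-C$ for $i_0\le i<m$.
\end{lemma}

\begin{proof}
We may assume that $\lambda_i$ exceeds a large constant. We construct a test which a fixed point rarely passes, but which $Y_s$ passes with probability bounded below.

By Lemma~\ref{lem:pp} for $t_{i-1}$ and $t_i$, if $i_0$ is large there is a time $a$ with
\[
a\le t_ie^{C_0\ell_{i-1}}=t_{i+k}\,e^{-\lambda_i},\qquad\E[U_a^-]\ge\omega:=c\,4^i\,\Gamma(1).
\]
Note that $\Gamma(t_{i+k})\le C\omega$, and that $|f|\le\omega/24$ if $i_0$ is large. Let $b=t_{i-k'}$, so that $\Gamma(b)\le C4^{-k'}\omega$. For large $k'$ this forces $a\ge2b$. The test statistic is
\[
S_s(x):=\log\int g_b(y-x)\,e^{U_{s+b,s+a}(y)}\dd y .
\]

\smallskip\noindent\emph{Step 1: a fixed point.}
Let $\psi$ be the profile of $U_a$, and define $x_1$ by $\bar\Phi(x_1)=9e^{-\lambda_i}$. Lemmas~\ref{lem:wait} and~\ref{lem:log} give $\psi(x_1)\le C\omega$. Also $-C\omega\le\psi(0)\le0$. So the chord of $\psi$ over $[0,x_1]$ has slope $\sigma\le C\omega/x_1$. By convexity $\psi(x)\ge\psi(0)+\sigma x$ for $x\le0$, whence $\omega\le\E[U_a^-]\le-\psi(0)+\sigma$. As $x_1$ is large, $\psi(0)\le-\frac34\omega$. By convexity again, $\psi(cx_1)\le-\omega/2$. Thus $\P(U_a>-\omega/2)\le e^{-c\lambda_i}$.

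By \eqref{eq:jensen}, $U_{s,s+a}(x)\ge S_s(x)-2\Gamma(b)$ with probability at least $\frac12$ given the noise after $s+b$. For large $k'$ we deduce that
\begin{equation}\label{eq:null}
\P(S_s(x)\ge-\omega/3)\le2e^{-c\lambda_i}\qquad\text{for every }x .
\end{equation}

\smallskip\noindent\emph{Step 2: the polymer.}
Let $a'=a-b+1$. Call a time $r$ \emph{good} if
\[
\log\int g_1(y-X_r)\,e^{U_{r+1,r+a'}(y)}\dd y\ge-\omega/6 .
\]
We claim that there is a constant $n$, not depending on $k'$, such that for each $s\le T_1/2$, one of the times $s+la'$, $0\le l<n$, is good with $\mathbf P$-probability at least $\frac12$.

Let $L=na'+1$. As $\lambda_i$ is large, $L\le t_{i+k}$, so that $\Gamma(L)+\log L\le C\omega$ with $C$ independent of $n$. By Lemma~\ref{lem:kin}, $|X_{s+L}-X_s|^2\le CL\omega$ with probability at least $\frac9{10}$. Let $\mathcal B$ be the set of paths which obey this bound and for which none of the $n$ times is good.

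The set $\mathcal B$ does not depend on the noise in the unit intervals $[s+la',s+la'+1]$, $0\le l\le n$. Averaging its weight over that noise replaces the kernel of each such interval by $e^{|f|}g_1$. Bound the last of these heat kernels by $1$, and integrate out the $n$ windows from last to first. Each window contributes at most $e^{|f|-\omega/6}$. With $u,v$ as in Lemma~\ref{lem:kin} for the interval $[s,s+L]$, the averaged weight is therefore at most
\[
e^{(n+1)|f|-n\omega/6}\iint_{|y-x|^2\le CL\omega}u(\dd x)v(y)\,\dd y\ \le\ e^{-n\omega/12+C\omega}\iint u(\dd x)\,g_L(y-x)\,v(y)\,\dd y .
\]
By \eqref{eq:jensen}, the last integral is at most $e^{U_t-\bar A}$, where $\E[\bar A^-]\le C\omega$. Two applications of Markov's inequality give $\mu(\mathcal B)\le e^{-n\omega/12+C\omega}$ with probability at least $\frac8{10}$. This proves the claim for large $n$.

Now let $s$ be uniform on $[0,T_1/2]$. Shifts by at most $T^{1/10}$ change its law by $o(1)$ in total variation. Hence $s+b-1$ is good with probability at least $1/(3n)$. The inequality $g_1(z)\le b\,e^{|d|^2/(2b-2)}g_b(z+d)$ shows that, in this case,
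\[
S_s(Y_s)\ge-\frac\omega6-\log b-\frac{|X_{s+b-1}-Y_s|^2}{2(b-1)} .
\]
By Lemmas~\ref{lem:log} and~\ref{lem:kin}, the last two terms have size at most $Cn^2\Gamma(b)$, except with probability $1/(6n)$. Choose $k'$ so that $Cn^2\Gamma(b)\le\omega/6$. Then $S_s(Y_s)\ge-\omega/3$ with probability at least $1/(6n)$.

\smallskip\noindent\emph{Step 3: conclusion.}
If an event has probability $\pi$ under the joint law of two variables, and at most $\pi_0$ under the product of their laws, then their mutual information is at least $\pi\log(1/\pi_0)-\log2$. Apply this for fixed $s,t$ to $\{S_s(Y_s)\ge-\omega/3\}$, with $\pi_0$ given by \eqref{eq:null}, and average over $s$ and $t$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:power}}
By Lemma~\ref{lem:log}, $\log t_{i_0+k}\le C\Lambda$. Each $\ell_l$ with $l\ge i_0+k$ appears with a plus sign in $k$ of the numbers $\lambda_i$, $i_0\le i<m$. Hence
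\[
\sum_{i_0\le i<m}\lambda_i\ge(k-C_0)\log t_m-C\Lambda\ge\tfrac1{10}\log T-C\Lambda .
\]
Mutual information with independent variables is superadditive. The intervals $[t_{i-k'},t_{i+k}]$ do not overlap when $i$ runs through a residue class modulo $k+k'$. So, by Lemma~\ref{lem:info}, the information $I_{s,t}$ between $Y_s$ and all the noise after time $s$ has average
\begin{equation}\label{eq:Ibar}
\bar I\ge c\log T-C\log\Gamma(T)-C\Lambda .
\end{equation}

Fix $t$, and let $p_s$ be the conditional density of $Y_s$ given the noise after time $s$. The Malliavin derivative of $U_t$ at $(s,y)$ is $\beta\mu[j_\delta(X_s-y)]$. The Clark--Ocone formula in reversed time thus gives
\[
\Var[U_t]=\beta^2\int_0^t\E\Big[\int p_s(y)^2\,\dd y\Big]\dd s .
\]
The integrand is the mean of $p_s(Y_s)$. By Jensen's inequality it is at least $\exp(I_{s,t}-\mathrm{Ent}(Y_s))$, where $\mathrm{Ent}$ is differential entropy. By \eqref{eq:spread}, and because the dimension is two, $e^{\mathrm{Ent}(Y_s)}\le CT_1\Gamma(T)$. Averaging over $t$, we obtain
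\begin{equation}\label{eq:varlow}
\max_{T_1\le t\le2T_1}\Var[U_t]\ge c\,\beta^2e^{\bar I}/\Gamma(T).
\end{equation}

For an upper bound, \eqref{eq:ehr} and $\psi(0)\le0$ give $\|U_t^-\|_2\le C\,\E[U_t^-]\le C\Gamma(T)$. Lemma~\ref{lem:wait} gives $\P(U_t>C\Gamma(T))\le t^{-3}$, and \eqref{eq:conc} gives $\|U_t\|_4\le\Gamma(T)+C\sqrt t\,\Lambda$. Therefore $\Var[U_t]\le C\Gamma(T)^2$. Together with \eqref{eq:Ibar} and \eqref{eq:varlow}, this yields $\Gamma(T)^C\ge T^c(\log T)^{-C}$.\qed

\section{Few valleys}\label{sec:few}

This section proves Proposition~\ref{prop:few}. We look for a time scale $\tau$ at which typical fluctuations are nearly as large as very rare ones. The noise in one slab then perturbs different valleys independently, and by much more than $K$, so that few of them can be nearly tied.

\subsection{Choice of scales}

\begin{lemma}\label{lem:M}
There is $c_1\in(0,\frac1{10}]$ such that $M_p(l)\ge T^{2c_1}$ for some dyadic $l\le T^{1/10}$ and all $p\ge\log T$.
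\end{lemma}

\begin{proof}
Let $M'(l):=M_{\log(l\vee T)}(l)$. Lemma~\ref{lem:sup}, with $l\vee T$ in place of $T$, gives
\[
\E A_{2l}\le2\,\E A_l+CM'(l),\qquad \E U_l\le\E A_l+CM'(l).
\]
By \eqref{eq:conc}, $M'(l)\le C\sqrt l\log^2l$ for $l\ge T^{1/10}$. The second inequality thus shows that $\E A_l/l\to0$, and iterating the first gives $-\E A_l\le C\sum_{n\ge0}2^{-n}M'(2^nl)$. For $l\le T^{1/30}$, the terms with $2^nl>T^{1/10}$ sum to at most $1$. By subadditivity over binary expansions,
\[
\Gamma(T^{1/30})\le C(\log T)\max\{M'(l):l\le T^{1/10}\text{ dyadic}\}.
\]
Now apply Proposition~\ref{prop:power} with $T^{1/30}$ in place of $T$.
\end{proof}

From now on $p=T^\kappa$, with $\kappa>0$ small. In the notation $p^{O(1)}$ the exponent does not depend on $\kappa$, so such factors are negligible next to any fixed power of $T$. An event holds \emph{with high probability} if it fails with probability at most $T^Ce^{-p/2}$.

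Let $\tau_0$ maximize $M_p(l)\,l^{-c_1}$ over dyadic $l\le T^{1/10}$, and put $M:=M_p(\tau_0)$. By Lemma~\ref{lem:M} and the bound $M\le Cp^{3/2}\sqrt{\tau_0}$,
\begin{equation}\label{eq:record}
T^{c_1}\le M\le T^{1/15},\qquad\tau_0\ge T^{c_1},\qquad M_p(l)\le M(l/\tau_0)^{c_1}\quad\text{for dyadic }l\le\tau_0 .
\end{equation}
Let $L$ be the smallest dyadic number with $L^{c_1}\ge p^2$, and define
\[
\tau:=\tau_0/L,\qquad S:=M/(p^2L),\qquad\rho:=p\sqrt{M\tau}.
\]
Then $M_p(\tau)\le M/p^2$, $\tau\le\rho^2$ and $\rho\le T^{1/10}$. By \eqref{eq:record} there is a dyadic $\tau'\le\tau/4$ with $\tau/\tau'=p^{O(1)}$ and $M_p(\tau')\le S/p$.

\begin{lemma}\label{lem:net}
Any ball of $\R^4$ centred at $0$, of radius $p^{O(1)}\sqrt{M\tau}$, has a partition into $p^{O(1)}$ cells such that, with high probability, $A_\tau$ oscillates by at most $S/10$ on each cell.
\end{lemma}

\begin{proof}
Cut $[0,\tau]$ into intervals of length $\tau'$. By Lemma~\ref{lem:sup}, with high probability $A^*_\tau\le M$, and the variable $A^*$ of each short interval is at most $CS/p$. Work on this event.

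Write $e^{A_\tau}$ as a bridge average of the product of the factors $e^A$ of the short intervals. Define $\tilde A$ by replacing the first and last factors with $e^{\E A_{\tau'}}$. For $|w|\le T$, bridges leaving $B(0,T^3)$ contribute less than half of either average, by the Gaussian tail of the bridge. Hence $|A_\tau-\tilde A|\le CS/p$ on $\{|w|\le T\}$, and $\tilde A$ oscillates by at most $CM$ there.

Because of the two heat kernels at the ends, $\tilde A(w)+|w|^2/(2\tau')$ is convex. Comparing values at distance $\sqrt{M\tau'}$ gives $|\nabla\tilde A|\le C\sqrt{M/\tau'}$ on $\{|w|\le T/2\}$. So cells of diameter $(S/p)\sqrt{\tau'/M}=p^{-O(1)}\sqrt{M\tau}$ have the required property.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $\psi$ be the profile of $A_\tau$. If $D^2/\log p$ exceeds a constant independent of $\kappa$, then $\psi(D)-\psi(-D)\ge S$.
\end{lemma}

\begin{proof}
For $1\le i\le L$, consider the i.i.d.\ variables
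\[
W_i:=\sup_w\Big(|A_{(i-1)\tau,i\tau}(w)-\E A_\tau|-\frac{|w|^2}{10L\tau_0}\Big)^+ .
\]
For the bridge from $0$ to $0$ on $[0,\tau_0]$, convexity gives $\Ebr[\exp(\sum_i|X_{i\tau}|^2/(5L\tau_0))]\le e$. Hence $|A_{\tau_0}-L\,\E A_\tau|\le1+\sum_iW_i$. By Lemma~\ref{lem:sup}, $\|W_1\|_p\le CM/p^2$. Rosenthal's inequality for nonnegative variables \cite{JSZ} gives
\[
M\le3+2\Big\|\sum_iW_i\Big\|_p\le3+Cp\big(L\,\E W_1+L^{1/p}\|W_1\|_p\big).
\]
It follows that $\E W_1\ge cpS$.

With high probability $A_\tau^*\le M$, and then only $|w|\le C\sqrt{L\tau_0M}$ matters in $W_1$. Choose points $w_1,\dots,w_n$, one in each cell given by Lemma~\ref{lem:net} for this ball. Then
\[
\E W_1\le S+\E\max_l|A_\tau(w_l)-\E A_\tau| .
\]
Suppose that $\psi(D)-\psi(-D)<S$. Since $\|A_\tau-\psi(0)\|_2\le CM$, the Cauchy--Schwarz inequality gives
\[
\E\max_l|A_\tau(w_l)-\psi(0)|\le S+CnM\bar\Phi(D)^{1/2}\le2S,
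\]
because $nM/S=p^{O(1)}$. In particular $|\E A_\tau-\psi(0)|\le2S$. So $\E W_1\le5S$, a contradiction.
\end{proof}

\subsection{Confinement of the paths}
For a finite measure $m$ on pairs of endpoints of a time interval, let $\mu_m$ be the corresponding mixture of Brownian bridges, weighted by $e^H$ and normalized.

\begin{lemma}\label{lem:wander}
\emph{(a)} For each $t\ge T$, with high probability the following holds outside a set of paths of $\mu$-measure $T^Ce^{-M}$: we have $\sup_{s\le T}|X_s|\le T^2$, and $|X_s-X_{k\tau}|\le\rho/2$ throughout the $k$-th slab for every $k<T/\tau$.

\emph{(b)} For each deterministic $m$ supported in $\{|w|\le T\}$, with high probability the measure $\mu_m$ on $[0,\tau]$ gives mass at least $\frac12$ to paths that stay within $\rho$ of the segment joining their endpoints.
\end{lemma}

\begin{proof}
On an interval $[s,s+l]$, let $\Delta=X_{s+l/2}-\frac12(X_s+X_{s+l})$ and $F=\log\int e^{A_{s,s+l}}\dd m$. Shearing by a tent function gives
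\[
\log\mu_m[e^{\theta\cdot\Delta}]=l|\theta|^2/8+F^\theta-F,\qquad F^\theta\overset d=F .
\]
Suppose $\|F-\E F\|_{p'}\le B$, with $B\ge1$. Taking $|\theta|=\sqrt{B/l}$ in the four axis directions, we find
\begin{equation}\label{eq:tent}
\mu_m\big(|\Delta|>C\sqrt{lB}\big)\le e^{-B}\qquad\text{with probability at least }1-5e^{-p'}.
\end{equation}
This applies to a subinterval of a longer polymer, by conditioning on the noise outside it. We may also restrict the two endpoints to any fixed set.

\emph{Scales above $T$.} For dyadic $l\in[2T,t]$, apply \eqref{eq:tent} on $[0,l]$ with $p'=l^{1/100}$ and $B=l^{0.55}$, as \eqref{eq:conc} allows. For the largest dyadic $l\le t$, the same argument with \eqref{eq:shear} gives $|X_l|\le C\sqrt{lB}$. Summing over $l$, with high probability $|X_T|/T\le T^{-1/5}$ outside a set of measure $e^{-M}$.

\emph{Scales between $1$ and $T$.} If $m$ is supported in $\{|w|\le4T^2\}$, Lemma~\ref{lem:sup} gives $\|F-\E F\|_p\le CM_p(l)$. For dyadic $l\le\tau$, we have $M_p(l)\le M$. For dyadic $l=n\tau\le T$, the variable $|A_l-n\,\E A_\tau|$ is at most $1$ plus a sum of $n$ copies of $A_\tau^*$, so $M_p(l)\le CnM$. We can thus apply \eqref{eq:tent} with $p'=p$ and $B=CM\max(1,l/\tau)$ to all dyadic subintervals of $[0,T]$, from the longest to the shortest.

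For $l\ge\tau$, each halving changes the mean velocity by at most $C\sqrt{M/\tau}$. So the displacement over a slab is at most $C(\log T)\sqrt{M\tau}$. The scales $l\le\tau$ add deviations of total size $C\sqrt{M\tau}$. Inductively, all endpoints stay in $B(0,T^2/2)$, as required.

\emph{Unit intervals.} The bridges that deviate by more than $C\sqrt M$ from their chord have probability at most $e^{-3M}$. By Markov's inequality, their contribution to $\int e^a\dd m$ is at most $e^{-2M}m(\R^4)$ with high probability. By Jensen's inequality and Lemma~\ref{lem:conc}, $\int e^a\dd m\ge e^{-M}m(\R^4)$ with high probability.

This proves (a). The same bounds for $l\le\tau$ prove (b).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:few}}
Since $M\ge K^2$, part (i) follows from Lemma~\ref{lem:wander}(a). So does part (ii) for $k=0$. Fix $k\ge1$, and condition on the noise outside the $k$-th slab.

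For a square $Q$ meeting $B(0,T^2)$, let $Y_Q$ be the log-weight of the paths which start the slab in $Q$, end it within $\rho$ of where they start it, and stay within $\rho$ of the segment between these two points. There are at most $T^5$ such squares. Split them into $100$ classes according to their coordinates modulo $10$. Within a class, the $Y_Q$ depend on disjoint parts of the noise and are independent. Their laws have no atoms, since adding a constant to the noise near $Q$ translates $Y_Q$.

\smallskip\noindent\emph{Step 1: each $Y_Q$ is spread out.}
Without the last restriction on the paths, $Y_Q$ would be a constant plus $\log\int e^{A}\dd m$, for a probability measure $m$ on pairs of endpoints. After a translation, $m$ is supported in $\{|w|\le3\rho\}$. By Lemma~\ref{lem:wander}(b), with high probability the restriction lowers this value by at most $\log2$. Let $\phi$ be the profile of $Y_Q$ minus the constant.

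Partition the ball into $n=p^{O(1)}$ cells as in Lemma~\ref{lem:net}. Choose $D^2=O(\log p)$ so that Lemma~\ref{lem:spread} applies and $n\bar\Phi(D)\le\frac14$. A union bound over the cells gives
\[
\phi(0)\le\psi(D)+S/10 .
\]
Some cell has $m$-mass at least $1/n$, and $\bar\Phi(3D)-T^Ce^{-p/2}>\bar\Phi(4D)$. Keeping only that cell gives
\[
\phi(4D)\ge\psi(3D)-S/10-\log(2n).
\]
By convexity, $\psi(3D)-\psi(D)\ge\psi(D)-\psi(-D)\ge S$. Hence $\phi(4D)-\phi(0)\ge S/2$. So the slope of $\phi$ on $[4D,\infty)$ is at least $S/(8D)$, which exceeds $2Kp$ if $\kappa$ is small.

Suppose that $\P(Y_Q>y)=\bar\Phi(x)\ge e^{-p}$, and let $x'=\max(x,4D)$. Then $x'\le\sqrt{2p}$, and the slope bound gives
\begin{equation}\label{eq:hazard}
\P(Y_Q\ge y+2K)\ge\bar\Phi(x'+1/p)\ge\tfrac12\bar\Phi(x')\ge\pi\,\P(Y_Q>y),
\end{equation}
where $\pi:=\frac12\bar\Phi(4D)=p^{-O(1)}$.

\smallskip\noindent\emph{Step 2: few near-ties.}
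Let $N=p/\pi$, and consider a class with more than $N$ squares. Choose $y$ with $\sum_Q\P(Y_Q>y)=N$, the sum being over the class. By Chernoff's bound, at most $3N$ of the $Y_Q$ exceed $y$, except with probability $e^{-N}$. By \eqref{eq:hazard},
\[
\sum_Q\P(Y_Q\ge y+2K)\ge\pi(N-T^5e^{-p})\ge p/2 .
\]
So some $Y_Q$ is at least $y+2K$, except with probability $e^{-p/2}$. Since $Y_Q\le U_t$ for every $Q$, we conclude that with high probability at most $300N$ squares in all satisfy $Y_Q>U_t-2K$.

\smallskip\noindent\emph{Step 3: conclusion.}
Remove the conditioning, and work also on the event of Lemma~\ref{lem:wander}(a). If $\mu(E_{k,Q})\ge e^{-K}$, then at least half of this mass is carried by non-exceptional paths. These start the slab in $Q$ or in one of its eight neighbours. So one of these nine squares $Q'$ has $Y_{Q'}\ge U_t-K-\log18>U_t-2K$. There are therefore at most $2700N=p^{O(1)}$ such squares $Q$, which is less than $\sqrt K$ if $\kappa$ is small. A union bound over $k$ completes the proof.\qed

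\appendix
\section{The free energy in intrinsic units}\label{sec:free}

We prove Lemma~\ref{lem:free} by a standard fractional moment argument, as in \cite{Lac}, from two known results.
\begin{itemize}
\item For $\vartheta\in\R$, let $\beta^2=2\pi/\log\eps^{-1}+\pi(\vartheta+c_j)/(\log\eps^{-1})^2$, with a suitable constant $c_j$. As $\eps\downarrow0$, the fundamental solution $Z^\eps_{0,1}(x,y)\,\dd x\,\dd y$ of the mollified stochastic heat equation converges in law, in the vague topology, to the Stochastic Heat Flow $\mathcal Z^\vartheta_{0,1}$ \cite[Proposition~1.5]{Tsai}.
\item For bounded $B\subset\R^2$, we have $\mathcal Z^\vartheta_{0,1}(\R^2\times B)\to0$ in probability as $\vartheta\to\infty$. This is due to \cite{CT}; see also \cite[Theorem~1.1]{BCT}.
\end{itemize}

Write $Z^\eps_{0,t}(\nu,Q)=\int\nu(\dd x)\int_QZ^\eps_{0,t}(x,y)\,\dd y$, where $Q$ runs over a tiling by unit squares. Let $\nu$ be a probability measure on the square containing the origin, so that $\nu*g_1\le Cg_2$. Averaging over the noise in $[0,1]$ by Jensen's inequality gives
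\[
\sum_Q\E\big[Z^\eps_{0,2}(\nu,Q)^{1/2}\big]\le C\sum_Q\E\big[Z^\eps_{0,1}(g_2,Q)^{1/2}\big].
\]
The terms on the right are dominated by the summable sequence $(\int_Qg_3)^{1/2}$. Each tends to zero as $\eps\downarrow0$ and then $\vartheta\to\infty$, by the two results above; the first moment controls the tail of $g_2$ and gives uniform integrability. Fix $\vartheta$ so that the sum is at most $\frac12$ for all small $\eps$.

Decompose paths according to the squares they visit at times $2,4,\dots,2n$. Subadditivity of the square root gives $\E[Z^\eps_{0,2n}(\delta_0,\R^2)^{1/2}]\le2^{-n}$. So the free energy at mollification scale $\eps$ is at most $-\log2$. Along this family $\delta^2/\eps^2\to e^{\vartheta+c_j}$. Rescaling, we get $f\le-c$ for all $\beta\le\beta_1$, for some $\beta_1>0$.

Finally, $f=\delta^{-2}f_1(\beta)$, where $f_1$ is the free energy at mollification scale $1$. By Jensen's inequality $f_1$ is nonincreasing. Thus $f\le f_1(\beta_1)<0$ for $\beta\ge\beta_1$.\qed

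\end{document}
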